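\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\p}{\mathfrak p}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ver}{ver}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Sel}{Sel}

\title{The noncommutative main conjecture for elliptic curves: false Tate curve case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
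Let $E/\Q$ be a semistable elliptic curve and $p$ an odd prime of good ordinary reduction at which the mod $p$ representation is surjective. We prove the main conjecture of Coates, Fukaya, Kato, Sujatha and Venjakob for $E$ over $\Q(\mu_{p^\infty},m^{1/p^\infty})$, for all $m$ prime to the conductor, assuming the commutative main conjecture over $\Q(\mu_{p^\infty})$ with $\mu=0$. For $p\ge5$ we also assume one inequality of the Bloch--Kato conjecture for the adjoint of $E$ over $\Q(\mu_p)^+$.
\end{abstract}

\section{Introduction}
The main conjecture of noncommutative Iwasawa theory, formulated by Coates \emph{et al.} \cite{CFKSV} and Fukaya--Kato \cite{FK}, has two halves. The first says that the $L$-values of all twists of a motive by Artin representations of a $p$-adic Lie group come from one element of a $K_1$ group. The second says that this element is a characteristic element of the Selmer group. For the Tate motive over totally real fields with $\mu=0$ it is a theorem of Kakde \cite{Ka13} and Ritter--Weiss \cite{RW}.

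For an elliptic curve $E$ without complex multiplication, the basic test case is the false Tate curve extension $\Q(\mu_{p^\infty},m^{1/p^\infty})$. Hachimori--Venjakob \cite{HV} studied the Selmer group, Kato \cite{Kato05} worked out the predicted congruences, and the Dokchitsers \cite{DD} tested the conjecture numerically. Bouganis--Dokchitser \cite{BoD} proved algebraicity of the $L$-values. Bouganis \cite{Bou} and Delbourgo--Ward \cite{DW} obtained special cases or weak forms of the congruences. Even granting all the congruences, one still needs the cyclotomic main conjecture for each twist $E\otimes\rho$. Here $\rho$ has dimension $(p-1)p^n$, and in general no cyclotomic Euler system is known for $E\otimes\rho$.

In this paper we deduce the whole conjecture from two commutative statements which do not involve $m$ (theorem \ref{main}). One is the usual main conjecture over $\Q(\mu_{p^\infty})$ with $\mu=0$. The other concerns a single adjoint $L$-value and is known for $p=3$. We do not prove these two statements in general. They can be verified in examples: for $X_1(11)$ and $p=3$ the conjecture follows unconditionally for every $m$ prime to $11$.

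We follow the strategy of Burns and Kato, in the form used by Kakde \cite{Ka} for local epsilon constants. Abelian elements are shown to be congruent by counting fixed points, and are then glued by a description of $K_1$. Our abelian elements come from Hida's Rankin--Selberg method \cite{Hida}. The fixed points are counted in their Fourier coefficients, as in \cite{RW08}, and the cusp form is isolated using Tate cohomology of deformation rings (compare \cite{TV}).

The main work is the cyclotomic main conjecture for $E\otimes\rho$. The representation $\rho$ is induced from an anticyclotomic character $\chi$ of a CM field. A twist $\chi\psi$ by a totally real character is not anticyclotomic, but $\prod_jL(E,\chi\psi^j,1)$ is an anticyclotomic central value over a larger field. The first reciprocity law of Bertolini--Darmon \cite{BD}, extended to totally real fields by Longo \cite{Lon} and Nekov\'a\v r \cite{Nek12}, applies to this product. This gives information only at characters of finite order, whereas the zeros of the characteristic series usually have infinite order. We therefore add tame variables by patching in the manner of Taylor--Wiles (see \cite{Swe,KN} for related uses of auxiliary primes). We do this so that all the zeros lie on one irreducible hypersurface, which meets a dense set of finite order slices. Trivial zeros at the auxiliary primes then tell us which factor of the product vanishes. We obtain a divisibility up to a shift by a root of unity. A comparison of $\lambda$-invariants as in \cite{GV} makes it an equality, and the functional equation removes the shift.

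Section \ref{review} fixes notation and section \ref{statement} states the theorem. Section \ref{measures} constructs the abelian $p$-adic $L$-functions and proves the congruences. Section \ref{special}, the core of the paper, proves the cyclotomic main conjecture for twists of root number $+1$. Section \ref{general} removes the condition on the sign and finishes the proof. Some algebraic lemmas are deferred to the appendix, section \ref{appendix}.

\section{Review of Selmer complexes and deformation rings}\label{review}
Fix an odd prime $p$ and an isomorphism $\overline\Q_p\cong\mathbb C$. Frobenius elements $\Fr_v$ are arithmetic. They correspond to uniformisers and are used to define Euler factors. We write $\Lambda(\cdot)$ for Iwasawa algebras and $J=\widehat{\Z_p^{ur}}$.

Throughout, $E/\Q$ is a semistable elliptic curve of conductor $N$ with newform $f$ and N\'eron periods $\Omega_\pm$. We assume that $E$ has good ordinary reduction at $p$ and that $\bar\rho:G_\Q\to\mathrm{Aut}(E[p])$ is surjective. Let $m>1$ be prime to $N$ and not a $p$th power. Put
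\[
M_n=\Q(\mu_{p^{n+1}}),\qquad F_n=M_n^+,\qquad \mathcal K=M_\infty(m^{1/p^\infty}),
\]
and $G=\Gal(\mathcal K/\Q)$, $H=\Gal(\mathcal K/M_\infty)$, $G_n=\Gal(\mathcal K/M_n)$, $\Gamma_n=\Gal(M_\infty/M_n)$. Then $G=H\rtimes\Z_p^\times$ and $G_n^{ab}=H_n\times\Gamma_n$, where $H_n=H/p^{n+1}$. The characters of $H_n$ are anticyclotomic for $M_n/F_n$. Let $\p$ be the prime of $F_n$ above $p$ and $U_n$ its group of principal units.

Call a newform $g$ \emph{allowable} if it has weight two, trivial character, residual representation $\bar\rho$, and squarefree level $N_g$ divisible by $N$ and prime to $pm$. Such a form is ordinary. Let $\alpha_g$ be its unit root, $T_g$ its Galois lattice over a $p$-adic integer ring $O$, with cyclotomic determinant, and $T_g^-$ the unramified quotient at $p$. We enlarge $O$ freely. Let $\delta$ be the unramified character with $\delta(p)=\alpha_gp^{-1/2}$. For an Artin representation $\rho$ and a finite set $S\ni p$ put
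\[
L_S^*(g,\rho)=\gamma_p(\tfrac12,\rho\otimes\delta)^{-1}L_S(g,\rho,1).
\]
Here $L_S$ omits the Euler factors at $S$, and $\gamma_p$ is the Deligne--Langlands gamma factor. If $\rho$ has conductor exponent $a$ and Euler polynomial $P_p(\rho,\cdot)$ at $p$, then
\[
\gamma_p(\tfrac12,\rho\otimes\delta)^{-1}=\epsilon_p(\tfrac12,\rho)^{-1}\Big(\frac{\sqrt p}{\alpha_g}\Big)^a\frac{P_p(\rho^*,\alpha_g^{-1})}{P_p(\rho,\alpha_g/p)} .
\]
For a Hecke character $\vartheta$ of finite order we define $L_S^*(g,\vartheta)$ likewise, using the gamma factor of $\Ind\vartheta$.

\subsection{Selmer complexes}
Let $K$ be a number field with $\bar\rho^{G_K}=0$ and let $S$ contain the places dividing $pN_g$. Let $\vartheta:G_{K,S}\to B^\times$ be a character with values in a complete noetherian local $O$-algebra with finite residue field. Let $C_S(K,g,\vartheta)$ be the mapping fibre of
\[
R\Gamma(G_{K,S},T_g\otimes\vartheta)\to\bigoplus_{v\mid p}R\Gamma(K_v,T_g^-\otimes\vartheta).
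\]
By duality and the Euler characteristic formula it is represented by a square matrix over $B$ in degrees $1,2$ (see \cite{Nek06}). Its determinant $A_S(g,\vartheta)$ is defined up to a unit and commutes with change of rings and with induction. Enlarging $S$ multiplies it by the same Euler factors as $L_S^*$. Imposing the unramified condition at the places of $S$ prime to $p$ gives the \emph{primitive} complex, whose determinant is $A_S$ divided by the Euler factors at those places.

\subsection{Deformation rings}
Let $S$ be a finite set of places of $F_n$ containing those dividing $pN$. Let $R_{n,S}$ classify deformations of $\bar\rho|_{G_{F_n,S}}$ which have cyclotomic determinant and, at $\p$, a rank one quotient lifting the unramified one. The character of this quotient makes $R_{n,S}$ a $\Lambda(U_n)$-algebra. It acts on the $\bar\rho$-part of the nearly ordinary Hilbert forms of weight two, trivial central character and level supported at $S$.

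Let $\bar R_{n,S}=R_{n,S}\otimes_{\Lambda(U_n)}\Z_p$, and let $\Phi_{n,S}(g)$ be the cotangent space of $\bar R_{n,S}\otimes O$ at $T_g$. We use two known facts.
\begin{enumerate}
\item[(R1)] $R_{n,S}$ is finite over $\Lambda(U_n)$. This follows from \cite{SW}, as finiteness can be checked after base change \cite[\S3]{KW}; see also \cite[Theorem 10.2]{Tho}. Note that $\bar\rho$ is distinguished at $\p$ and is not dihedral over $F_n$.
\item[(R2)] For $v\notin S$, the order of $\Phi_{n,S\cup\{v\}}(g)$ is at most $\#\Phi_{n,S}(g)\cdot\#\big(O/L_v(1,\ad g)^{-1}\big)$. Indeed the last factor bounds the group of ramified local classes at $v$.
\end{enumerate}

\section{Statement of the main theorem}\label{statement}
Let $\mathcal S$ be the Ore set of $a\in\Lambda(G)$ with $\Lambda(G)/\Lambda(G)a$ finitely generated over $\Lambda(H)$. Let $\partial:K_1(\Lambda(G)_{\mathcal S})\to K_0(\mathfrak M_H(G))$ be the boundary map of \cite{CFKSV}, and let $\mathcal X$ be the Pontryagin dual of $\Sel_{p^\infty}(E/\mathcal K)$. When $\mu=0$ the conjecture of \cite{CFKSV,FK} reads as follows.

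\begin{conjecture}\label{conj}
There is $\mathcal L\in K_1(\Lambda(G)_{\mathcal S})$ such that
\begin{itemize}
\item[(i)] for every Artin representation $\rho$ of $G$,
\[
\mathcal L(\rho)=L^*_{\{q\mid pm\}}(f,\rho)\big/\Omega_+^{d^+(\rho)}\Omega_-^{d^-(\rho)},
\]
where $d^\pm(\rho)$ are the multiplicities of $\pm1$ for complex conjugation;
\item[(ii)] $\partial\mathcal L=[\mathcal X]$.
\end{itemize}
\end{conjecture}

Our two hypotheses are these.
\begin{itemize}
\item[(C)] The main conjecture holds for $E$ over $\Q(\mu_{p^\infty})$, with $\mu=0$. That is, the Mazur--Swinnerton-Dyer element of $\Lambda(\Z_p^\times)$, with values $L_S^*(f,\psi)/\Omega_{\psi(-1)}$, is nonzero modulo $p$ on every branch and is a unit multiple of $A_S$ for the tautological character. This does not depend on $S$.
\item[(A)] Let $d$ and $D$ be the degree and discriminant of $F_0$. Then $\Phi_{0,\{v\mid pN\}}(f)$ is finite, and its order has $p$-adic valuation at most that of
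\[
(1-\alpha_f^2)\,D^2\,L_{\{v\mid N\}}(1,\ad f/F_0)\big/(\pi i\,\Omega_+\Omega_-)^d .
\]
\end{itemize}

\begin{theorem}\label{main}
Assume (C) and (A). Then conjecture \ref{conj} holds for every $m$.
\end{theorem}

The main step is the following statement about individual twists.

\begin{theorem}\label{abelian}
Assume (C) and (A), and let $S$ consist of the places dividing $pmN$. For every $n$ and every character $\chi$ of $H_n$, the function $\psi\mapsto L_S^*(f,\chi\psi)/(\Omega_+\Omega_-)^{[F_n:\Q]}$ on finite order characters of $\Gamma_n$ is given by an element of $\Z_p[\chi][[\Gamma_n]]$. This element is a unit multiple of $\psi\mapsto A_S(f,\chi\psi)$.
\end{theorem}

\begin{remark}
Hypothesis (A) is one inequality in the Bloch--Kato conjecture for $\ad f$ over $F_0$. For $p=3$ we have $F_0=\Q$, and (A) holds by the work of Wiles and Taylor--Wiles: see \cite{DFG}, and \cite[Proposition 2.27]{DDT} for the factor $1-\alpha_f^2$. In (C) one divisibility is due to Kato \cite{Kato04}, so that (C) amounts to the vanishing of $\mu$-invariants and an equality of $\lambda$-invariants. On the trivial branch the main conjecture is proved in \cite{SU}.
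\end{remark}

\begin{example}
Let $E=X_1(11)$ and $p=3$. The Mazur--Swinnerton-Dyer element, with no Euler factors removed away from $3$, is a unit on both branches (compare \cite{DD}). So (C) follows from Kato's theorem, and conjecture \ref{conj} holds for every non-cube $m$ prime to $11$. The element $\mathcal L$ need not come from $K_1(\Lambda(G))$. For instance it does not when $29\mid m$, because $\#E(\mathbb F_{29})=30$.
\end{example}

From now on we assume (C) and (A).

\section{Rankin--Selberg measures and congruences}\label{measures}
\subsection{The measure}
Write $F=F_n$ and $M=M_n$, and let $d,D$ be the degree and discriminant of $F$. Let $\mathcal G_S$ be the Galois group of the maximal abelian pro-$p$ extension of $M$ unramified outside $S$, with Artin symbol $[\cdot]$. For an idele $b$ of $F$ put $\nu(b)=\epsilon_{M/F}(b)[b]^{-1}$, where $\epsilon_{M/F}$ is the quadratic character. For a finite idele $y$ define
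\[
\theta(y)=1_{O_S^\times}(y_S)\,\langle y_\p\rangle\sum_{N\mathfrak a=(y)}[\mathfrak a]\ \in\Lambda(U_n\times\mathcal G_S),\qquad \mathcal E(y)=\prod_v\mathcal E_v(y_v).
\]
Here $O_S=\prod_{v\in S}O_v$, the $\mathfrak a$ are integral ideals of $M$, and $\langle\cdot\rangle$ is the projection to $U_n$. The local factors are $\mathcal E_\p=1_{O_\p^\times}$ and
\[
\mathcal E_v(y)=\begin{cases}\sum_{j=0}^{v(y)}\nu(\varpi_v)^j& v\notin S,\\[2pt]
-\nu(\varpi_v)^{-1}1_{v(y)\ge1}+\sum_{a\in k_v^\times}\nu(a)\sum_{j=0}^{v(y)-2}\nu(\varpi_v)^j& v\in S,\ v\ne\p .\end{cases}
\]
Put
\begin{equation}\label{kernel}
h(y)=\sum_{\xi\in F,\ 0\ll\xi\ll1}\theta(\xi y)\,\mathcal E((1-\xi)y).
\end{equation}

Specialise at finite order characters of $U_n$ and $\mathcal G_S$, and call the second one $\vartheta$. Then $\theta$ is the Fourier coefficient function of a weight one form in the automorphic induction $\sigma$ of $\vartheta$. Up to a scalar, $\mathcal E$ is that of the weight one Eisenstein series attached to a Schwartz function $\phi_1\otimes\phi_2$, whose local coefficients are $\int\phi_1(y/b)\hat\phi_2(b)\nu(b)d^\times b$. At $v\in S\setminus\{\p\}$ we have taken $\phi_1=1_{\varpi^2O}$ and $\phi_2=\nu1_{O^\times}$, and multiplied by $Nv/\tau_v(\vartheta)$. Here $\tau_v(\vartheta)$ is minus the Gauss sum of $\nu|_{k_v^\times}$. It is a $p$-adic unit, equal to $1$ if $\nu$ is unramified at $v$. Put $\tau=\prod\tau_v$.

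Both expansions have zero constant term. So $h$ is the coefficient function of their product, a form of weight two and trivial central character. Hecke operators act by $(T_vh)(y)=h(y\varpi_v)+Nv\,h(y/\varpi_v)$. Let $e$ be the projector to the $\bar\rho$-part and regard $p$ as an idele supported at $\p$. Hida's ordinary projector defines
\[
Z(t)=\lim_k\,(teh)(p^{k!}),\qquad Z\in\Hom_{\Lambda(U_n)}\big(R_{n,S},\Lambda(U_n\times\mathcal G_S)\big).
\]
At the trivial character of $U_n$ this factors through a reduced classical Hecke algebra. After inverting $p$ we may therefore evaluate it at the idempotent $e_g$ of the base change of an allowable $g$ whose level is supported in $S$.

\begin{proposition}\label{interp}
For every finite order character $\vartheta$ of $\mathcal G_S$,
\[
Z(e_g)(\vartheta)=u\,\frac{\pi^d\,L_S^*(g,\vartheta)}{\tau(\vartheta)\,(1-\alpha_g^2)\,D^2\,L_{S\setminus\{\p\}}(1,\ad g/F)} .
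\]
Here $u$ is a $p$-adic unit independent of $\vartheta$, which depends on $S$ only through powers of the $Nv$.
\end{proposition}

\begin{proof}
Let $\Pi$ be the base change of $g$, and let $\alpha=\alpha_g$, $\beta=p/\alpha$. Choose an antiholomorphic $\varphi\in\Pi$ which is spherical outside $S$ and has Kirillov function $1_{O^\times}$ at $v\in S\setminus\{\p\}$. At $\p$ take the Jacquet integral of the section $f_\varphi\in\Ind(\delta^{-1},\delta)$ which is $1$ on $K_0(\p^k)$ and zero outside $BK_0(\p^k)$, for large $k$. We compute $I=\int\varphi h$ in two ways, ignoring powers of $2$ and $i$. On $ZN\backslash GL_2$ we use the measure $|y|^{-1}d^\times y\,dk$, where maximal compact subgroups have volume one. Let $\mathsf d$ generate the different at $\p$, so $|\mathsf d|=D^{-1}$.

Unfolding the Eisenstein series gives $I=\pi^{-2d}L_S(g,\vartheta,1)\prod_{v\in S}\Psi_v$, with $\Psi_v=\int W_\varphi W_\theta f_{\mathcal E}$. For $v\ne\p$ the section $f_{\mathcal E}$ is supported on $BK_0(v^2)$, so $\Psi_v=\mathrm{vol}(K_0(v^2))Nv/\tau_v$. At $\p$ we exchange the roles of the two principal series:
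\[
\int W_\varphi W_\theta f_{\mathcal E}=\pm\gamma(\tfrac12,\sigma_\p\otimes\delta)^{-1}\int W_{\mathcal E}W_\theta f_\varphi .
\]
By uniqueness of trilinear forms \cite{Pra}, this can be checked on sections with disjoint supports in $\mathbb P^1$. There, inserting the Jacquet integrals turns the two sides into integrals of the two Hecke zeta integrals of $\sigma_\p$ related by the local functional equation. The integral on the right equals $\mathrm{vol}(K_0(\p^k))D^{1/2}\delta(\mathsf d)$. The gamma factor is that of $\Ind\vartheta\otimes\delta$, up to a fourth root of unity independent of $\vartheta$.

On the other hand, let $h_\Pi$ be the projection of $h$ to $\Pi$. The Rankin--Selberg formula for the Petersson product gives
\[
I=\pi^{-3d}D^{1/2}L_S(1,\ad g/F)\prod_{v\in S}\frac{\zeta_v(2)}{\zeta_v(1)}\int W_{h_\Pi}W_\varphi\,d^\times y .
\]
For $v\neq\p$ the local factor is $Nv^2\,\mathrm{vol}(K_0(v^2))W_{h_\Pi}(1)$. At $\p$, write $W_{h_\Pi}$ as the Jacquet integral of $f_h\in\Ind(\delta,\delta^{-1})$. By Plancherel's formula the factor is $\zeta_\p(1)\mathrm{vol}(K_0(\p^k))f_h(1)$. The coefficient of $\alpha^{v(y)}$ in the expansion of $h_\Pi(y)$ near $y_\p=0$ is
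\[
\delta(\mathsf d)D^{-1}\frac{1-\alpha/p\beta}{1-\beta/\alpha}f_h(1),
\]
as one sees on the spherical vector. This coefficient is $Z(e_g)(\vartheta)$. Now compare the two expressions for $I$. Use that $D\delta(\mathsf d)^2$ and $1-\beta/\alpha$ are units, and that $L_\p(1,\ad g)^{-1}=(1-p^{-1})(1-\alpha/p\beta)(1-\alpha^{-2})$.
\end{proof}

\subsection{The congruences}\label{congsec}
In this subsection $S$ consists of the places above a finite set of primes containing those dividing $pmN$. Write $R_j=R_{j,S}$ and $\Sigma_j=\Gal(F_j/F_0)$. Fix $n$. Choose primes $v_1,\dots,v_a$ of $F_n$, outside $S$ and split over $F_0$, such that
\begin{itemize}
\item the elements $Y_{i,\sigma}=T_{\sigma v_i}-a_{v_i}(f)$ generate $R_n$;
\item for $j\le n$, their analogues over $F_j$ separate $\bar\rho$ from the finitely many other residual systems of eigenvalues.
\end{itemize}
We get surjections $P_j=\Z_p[[Y_{i,\sigma}:\sigma\in\Sigma_j]]\to R_j$. The point $\lambda:R_j\to\Z_p$ given by $f$ is the constant term.

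\begin{lemma}\label{pres}
There are $g_1,\dots,g_b\in P_n$ such that, for each $j\le n$, the $p^jb$ conjugates of their images in $P_j$ generate the kernel of $P_j\to R_j$. Together with $p$ they form a regular sequence, and $R_j$ is finite free over $\Lambda(U_j)$.
\end{lemma}

\begin{proof}
As $\bar\rho$ is absolutely irreducible and the determinant is fixed, the universal representation extends uniquely to a semilinear action of $G_{F_0}$ on $R_n^2$ lifting $\bar\rho$. Hence $R_j$ is the largest quotient of $R_n$ on which $\Gal(F_n/F_j)$ acts trivially.

Let $\mathcal C$ be the tangent complex of the problem over $F_0$. It has $h^1-h^2=[F_0:\Q]$. Let $I=\ker(P_n\to R_n)$. An invariant functional on $I/\mathfrak mI$ defines an equivariant small extension of $R_n$. The obstruction to lifting the semilinear action, with its line at $\p$, lies in $H^2(\mathcal C)$. If it vanishes, the extension splits equivariantly, so the functional comes from an invariant tangent vector of $P_n$. These vectors form a space of dimension $a$, and those killing $I$ form $H^1(\mathcal C)$. Thus $(I/\mathfrak mI)_{\Sigma_n}$ has dimension at most $b=a-[F_0:\Q]$, and $I$ is generated by $b$ orbits. Since $p^jb=\dim P_j-\dim\Lambda(U_j)$, the rest follows from (R1).
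\end{proof}

Let $C_p\subset\Sigma_j$ have order $p$, and let $\ver:P_{j-1}\to P_j$ send $Y_{i,\bar\sigma}$ to $\prod_{\sigma\mapsto\bar\sigma}Y_{i,\sigma}$. Let $\mathcal F_j$ be the module of continuous $\Z_p$-linear maps $P_j\to\Lambda(U_j)$. It contains $\mathcal M_j=\Hom_{\Lambda(U_j)}(R_j,\Lambda(U_j))$, which is free of rank one over $R_j$. Define $\ver:\mathcal F_{j-1}\to\mathcal F_j$ using $U_{j-1}\subset U_j$ and extending by zero from the $C_p$-fixed monomials.

The transfer identifies $G_{j-1}^{ab}$ with $(G_j^{ab})^{C_p}$. In particular it identifies all the $\Lambda(\Gamma_j)$ with one ring $\Z_p[[X]]$. Let $Z_j\in\mathcal M_j[[G_j^{ab}]]$ be the image of the measure $Z$ over $F_j$. On $G_j^{ab}$ the character $\nu$ is unramified outside $p$, so $\tau=1$.

\begin{lemma}\label{count}
$Z_j$ is $\Sigma_j$-invariant, and $Z_j-\ver Z_{j-1}\in\Tr_{\Sigma_j}\big(\mathcal F_j[[G_j^{ab}]]\big)$.
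\end{lemma}

\begin{proof}
We have $e=\lim_k\prod_{i,\sigma}(1-Y_{i,\sigma}^{k!})$. Fix $k$ and a monomial in the $Y$'s, and expand this product, the Hecke operators and (\ref{kernel}). We obtain a finite sum of elements of $U_j\times G_j^{ab}$ with integer weights. A term is indexed by a set of variables, the ideal by which $y$ is shifted, the element $\xi$, the ideal $\mathfrak a$, and the ideal $\mathfrak b$ recording the exponents in $\mathcal E$. The group $\Sigma_j$ permutes the pairs consisting of a monomial and an index.

All these ideals are prime to $p$, and $F_j/F_{j-1}$ is unramified outside $p$. So the $C_p$-fixed pairs are exactly the pairs of level $j-1$, and their group elements correspond under $\ver$. The other pairs have trivial stabiliser and contribute a trace.

It remains to see that the two weights of a fixed pair agree modulo the order $p^s$ of its stabiliser $\Sigma'$. Signs agree since $p$ is odd. The Hecke operators are at split primes, so they contribute $w^{p^s}$ and $w^{p^{s-1}}$ for some integer $w$. A place $v\in S$ of $F_j^{\Sigma'}$ contributes either a sign, or the numbers $\#(O_{F_j}/v)^\times$ and $\#(O_{F_{j-1}}/v)^\times$. These are congruent because $\Sigma'$ acts freely on the complement of the smaller group. Finally let $k\to\infty$.
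\end{proof}

\begin{theorem}\label{cong}
For each $n$ the following hold.
\begin{itemize}
\item[(a)] There is $L_n\in\Lambda(G_n^{ab})$ with $L_n(\vartheta)=L^*_S(f,\vartheta)/(\Omega_+\Omega_-)^{[F_n:\Q]}$. For $n\ge1$ it satisfies $L_n\equiv\ver L_{n-1}$ modulo $\Tr_{\Sigma_n}\Lambda(G_n^{ab})$.
\item[(b)] The ring $\bar R_{n,S}$ is reduced. There is $\mathbf L_n\in R_n[[G_n^{ab}]]$ whose value at any allowable $g$ with level supported in $S$ is a nonzero constant times $\vartheta\mapsto L_S^*(g,\vartheta)$. Its value at $f$ is a unit times $L_n$.
\end{itemize}
\end{theorem}

\begin{proof}
Let $\eta^0$ generate $\mathcal M_0$. As $\bar R_{0,S}$ is a complete intersection, $\eta^0(e_f)$ is a unit times $1/\#\Phi_{0,S}(f)$ \cite[\S5]{DDT}. Write $Z_0=\mathbf y\eta^0$. By proposition \ref{interp}, (A) and (R2), the image of $\lambda(\mathbf y)$ in $\Z_p[[X]]$ is a constant of valuation $\le0$ times the product of the branches of the Mazur--Swinnerton-Dyer element. By (C), the coefficient of some power $X^{i_0}$ is a unit.

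Let $\eta_j\in\mathcal M_j$ be the coefficient of $X^{i_0}$ in the image of $Z_j$ under the augmentation of $H_j$. Then $\eta_0$ generates $\mathcal M_0$. By lemmas \ref{count} and \ref{division}(i), every $\eta_j$ generates $\mathcal M_j$. Modulo the augmentation of $U_n$, the generator $\eta_n$ factors through a reduced Hecke algebra. Hence $\bar R_{n,S}$ is that algebra, and $\eta_n(e_g)\ne0$. Define $\mathbf L_j$ by $Z_j=\mathbf L_j\eta_j$. Its values are as stated, by proposition \ref{interp}.

In particular $L_j=c_j\lambda(\mathbf L_j)$ for some constant $c_j$. The image of $L_j$ in $\Z_p[[X]]$ is the norm to $\Lambda(\Gamma_j)$ of the Mazur--Swinnerton-Dyer element. Both it and the image of $\lambda(\mathbf L_j)$ have $\mu=0$, so $c_j\in\Z_p^\times$.

Apply lemma \ref{division}(ii) to the coefficient of $\gamma X^i$ in $\mathbf L_n$, for each $\gamma\in H_n^{C_p}$, with $\Sigma'$ the stabiliser of $\gamma$. The remaining $\gamma$ have trivial stabiliser. This gives the congruence of (a) for the elements $\lambda(\mathbf L_j)$. In particular their images in $\Z_p[[X]]$, for $j=n$ and $n-1$, agree modulo $p^n$. The same is true of the two norms, by lemma \ref{k1}(i). Hence $c_n\equiv c_{n-1}\bmod p^n$. As $p^n$ times an invariant is a trace, (a) follows.
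\end{proof}

\subsection{Consequences}
Let $g$ be allowable and let $S$ consist of the places dividing $pmN_g$.

\begin{corollary}\label{degree}
For every character $\chi$ of $H_n$, the power series $\psi\mapsto A_S(g,\chi\psi)$ and $\psi\mapsto\mathbf L_n(g,\chi\psi)$ have $\mu=0$ and the same Weierstrass degree.
\end{corollary}

\begin{proof}
Both are specialisations of elements of $R_n[[G_n^{ab}]]$. So the assertion may be checked for $g=f$ and $\chi=1$, where it follows from (C).
\end{proof}

\begin{corollary}\label{uniform}
There is $\Omega\ne0$, depending only on $g$ and $n$, with the following property. For every finite set $Q$ of places of $F_n$ outside $S$, there is $L_Q\in O[[\mathcal G_{S\cup Q}]]$ with $L_Q(\vartheta)=L^*_{S\cup Q}(g,\vartheta)/\tau(\vartheta)\Omega$.
\end{corollary}

\begin{proof}
The Fitting ideal of $\ker(\bar R_{n,S\cup Q}\otimes O\to O)$ annihilates this kernel. So the Fitting ideal of $\Phi_{n,S\cup Q}(g)$ clears the denominator of $Z(e_g)$. The group $\Phi_{n,S}(g)$ is finite by theorem \ref{cong}(b). By (R2), the growth of the denominator with $Q$ is cancelled by the adjoint Euler factors in proposition \ref{interp}.
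\end{proof}

\begin{lemma}\label{fe}
Let $\vartheta$ be a character of $M_n$ of $p$-power order. Suppose its set of ramified primes is prime to $N_g$ and stable under complex conjugation. Up to a constant, $\psi\mapsto L^*_{\{p\}}(g,\vartheta\psi)$ is given by an element of $O[[\Gamma_n]]$. It has the same divisor as $\psi\mapsto L^*_{\{p\}}(g,\vartheta^{-1}\psi^{-1})$.
\end{lemma}

\begin{proof}
Use proposition \ref{interp} with the smallest possible $S$. It shows that the function is meromorphic, with poles at most at the zeros of the factors $1-a_v\vartheta\psi(v)/Nv$ for $v\mid N_g$. These zeros are finite order twists of the cyclotomic character.

By the complex functional equation, the two functions in the statement differ by the product of the epsilon factors away from $p$. This is a constant times the value of $\psi$ at a fixed element. So the divisors agree. A pole would then also be a finite order twist of the inverse cyclotomic character, which is impossible.
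\end{proof}

\section{A special case}\label{special}
Fix $n$, put $M=M_n$ and $F=F_n$, and let $\chi$ be a character of $H_n$. Let $g$ be allowable and let $S$ consist of the places dividing $pmN_g$. Let $A,L\in O[[\Gamma_n]]=O[[X]]$ be the primitive algebraic and analytic series for $\chi$; the second is given by lemma \ref{fe}. Regard them as functions of $\psi$, and put $A^\iota(\psi)=A(\psi^{-1})$ and $A^\zeta(\psi)=A(\zeta\psi)$. In this section divisibility is always meant after inverting $p$. Complex conjugation is denoted by $c$.

\begin{theorem}\label{plus}
If $L(g/M,\chi,s)$ has root number $+1$, then $A$ and $L$ have the same divisor.
\end{theorem}

It is enough to prove the following.

\begin{proposition}\label{shift}
Under the same hypothesis there is a character $\zeta$ of $\Gamma_n$ of finite order such that $A^\zeta$ divides $L$ or $L^\iota$.
\end{proposition}

Indeed, $c$ exchanges $\chi$ and $\chi^{-1}$. So the divisor of $L$ is stable under $\iota$ by lemma \ref{fe}, and that of $A$ is stable by global duality \cite{Nek06}. By corollary \ref{degree} and the proposition, $A^\zeta$ and $L$ have the same divisor. The divisor of $A$ is therefore stable under translation by $\zeta^2$, hence by $\zeta$, since $p$ is odd. This proves the theorem.

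We may assume that $A$ has a zero.

\subsection{Toric periods}\label{toric}
Let $F'/F$ be a finite abelian $p$-extension and $M'=MF'$. Let $\chi'$ be the product of $\chi|_{M'}$ with an anticyclotomic character of $p$-power order unramified outside $p$. The root number of $(g/M',\chi')$ is again $+1$. So there is a totally definite quaternion algebra $B$ over $F'$ whose finite ramified places are the places dividing $N_g$ that are inert in $M'$. The transfer $\Pi_B$ of $g$ admits nonzero local $\chi'$-equivariant functionals for the torus $\mathsf T=M'^\times/F'^\times$. Put $\mathcal T=\mathsf T(F')\backslash\mathsf T(\A_f)$.

Choose $O$-valued vectors $\phi,\phi'\in\Pi_B$, spherical outside $S$, on which the local functionals for $\chi'$ and $\chi'^{-1}$ do not vanish. At the places above $p$ we can and do take translates of the spherical vector, since these span.

Let $Q$ be a finite set of places outside $S$ which split in $M'$. For $v\in Q$ identify $\mathsf T(F'_v)$ with the diagonal torus, and put
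\[
e_v=Nv^{-1}\sum_{x\in\varpi^{-1}O/O}\mathbf e(-x)\begin{pmatrix}1&x\\0&1\end{pmatrix},
\]
where $\mathbf e$ is an unramified additive character. This operator sends the spherical Kirillov function to $1_{1+\varpi O}$, whose zeta integral against any tame character is $(Nv-1)^{-1}$. Let $\mathcal U\subset\mathsf T(\A_f)$ be fixed and small at $S$, equal to $1+\varpi O$ at $Q$, and maximal elsewhere. For a character $\xi$ of $\mathcal T/\mathcal U$ put
\[
\mathcal P(\xi)=\sum_{t\in\mathcal T/\mathcal U}\chi'\xi(t)\,\Big(\prod_{v\in Q}e_v\,\phi\Big)(t).
\]
Define $\mathcal P'(\xi)$ in the same way with $\phi'$ and $(\chi'\xi)^{-1}$. For $\xi$ of $p$-power order and trivial at the places of $S$, Waldspurger's formula \cite{Wal} gives
\begin{equation}\label{wald}
\mathcal P(\xi)\mathcal P'(\xi)=c_0\,L_{S\cup Q}(g/M',\chi'\xi,1),
\end{equation}
with $c_0\ne0$ independent of $Q$ and $\xi$.

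The next lemma is the theorem of Vatsal and Cornut--Vatsal. We include the argument because $\chi$ has tame ramification.

\begin{lemma}\label{vatsal}
Let $F'=F_{n'}$ with $n'\ge n$, and let $\mathcal W$ be the maximal torsion-free pro-$p$ quotient of $\mathcal T$. Then $L(g/M',\chi\omega,1)\ne0$ for some character $\omega$ of $\mathcal W$ of finite order.
\end{lemma}

\begin{proof}
Suppose not, and let $\mathcal T_0=\ker(\mathcal T\to\mathcal W)$. By Waldspurger's theorem, $\int_{\mathcal T_0}\chi\phi=0$ for all $\phi\in\Pi_B$. Let $\mathcal T_1$ be the maximal compact subgroup of $\mathsf T(\A_f^{\p})$. It has finite index in $\mathcal T_0$ and equals $\mathcal T_0\cap\mathsf T(\A_f^\p)$. Take $\phi\ne0$ on which $\mathcal T_1$ acts by $\chi^{-1}$, and representatives $t_i$ for $\mathcal T_0/\mathcal T_1$. Then
\[
\sum_i\chi(t_i)\phi(t_ib)=0\qquad\text{for all }b\in\mathsf T(\A_f)PGL_2(F'_\p).
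\]
The $t_i$ are distinct modulo the $\p$-rational elements in the sense of \cite{CV}. By Theorem 2.9 and Corollary 2.10 of \emph{loc.\ cit.}, at any finite level the tuple $(t_ib)_i$ takes all values permitted by the reduced norms. Every class of reduced norms occurs, because $\p$ is not split in $M'$. So $\phi$ is constant on the fibres of the reduced norm, which is absurd.
\end{proof}

\subsection{The reciprocity law}
Keep $F'$ and $\chi'$ fixed. For infinitely many $l$ let $Q_l$ be a set as above, and let $\xi_l$ be a character of the corresponding group $\mathcal T/\mathcal U$ with values in $(O/p^l)^\times$. Assume $\xi_l$ has $p$-power order and is trivial at $S$. Put $W_l=(T_g/p^l)\otimes\chi'\xi_l$.

\begin{proposition}\label{es}
Suppose that for some constant $C$:
\begin{itemize}
\item[(a)] $p^C$ kills $H^1(M'_v,W_l)$ for all $v$ above $Q_l$;
\item[(b)] $\xi_l\not\equiv1\bmod p^C$ on the inertia group at some place above $Q_l$;
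\item[(c)] the exponent of $H^1(C_{S\cup Q_l}(M',g,\chi'\xi_l))$ tends to infinity.
\end{itemize}
Then $\mathcal P(\xi_l)\mathcal P'(\xi_l)$ tends to zero.
\end{proposition}

\begin{proof}
Call a sequence of elements \emph{large} if their orders tend to infinity. By (c) there is a large class $\mathbf s\in H^1(G_{M',S\cup Q_l},W_l)$ which dies in the cohomology of the quotient $W_l^-$ at $p$. Here we use that the local groups $H^0(W_l^-)$ are bounded, as $\alpha_g$ is not a root of unity.

\emph{The prime $\ell$.} Let $M''/M'$ be cut out by $T_g/p^l$ and $\chi'\xi_l$. Its Galois group has a central element acting as $-1$ on $W_l$, so $\mathbf s$ restricts to a large homomorphism on $G_{M''}$. The homomorphisms $\mathbf s(\gamma)$ and $c\,\mathbf s(c\gamma c)$ are equivariant for the twists by $\chi'\xi_l$ and by its inverse. By (b) and the absolute irreducibility of $\bar\rho$, the $O$-span of their joint image contains $\mathfrak aW_l\oplus0$ for an ideal $\mathfrak a$ with large generator.

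A group is not the union of two proper subgroups. So there is $\gamma\in G_{M''}$ such that both $c$-eigencomponents of $\mathbf s(c\gamma c)+\mathbf s(\gamma)$ are large. Choose a prime $\ell$ of $F'$ whose Frobenius is close to $c\gamma$. It is inert in $M'$, and $N\ell+1\equiv a_\ell\equiv0\bmod p^l$. Both eigencomponents of $\mathbf s(\Fr_\ell^2)$ are large.

\emph{The Shimura curve.} Write $\phi$ as a translate of a vector $\phi_0$ of neat level prime to $p$. Change the invariants of $B$ at $\ell$ and at one real place. Let $\mathcal J$ be the Jacobian of the resulting Shimura curve, with the same level and trivial central character. We recall the \v Cerednik--Drinfeld description from \cite[\S5]{BD} and \cite[\S1]{Nek12}.
\begin{itemize}
\item The reduction of $\mathcal J$ at $\ell$ is toric. Up to a fixed sign, $\Fr_\ell$ acts on the character group $\mathcal Y$ as the Atkin--Lehner involution $w$ at $\ell$.
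\item The vertices of the dual graph are two copies of the finite set on which $\phi_0$ lives. They are exchanged by $w$, and adjacency is given by $T_\ell$.
\item The CM point attached to $b\in B^\times(\A_f^\ell)$ reduces to the component attached to $b$, compatibly with the action of $\mathcal T$.
\end{itemize}
The function $(\phi_0,\phi_0)$ is harmonic modulo $p^l$, so it defines a functional on the $p$-part $\Phi_\ell$ of the component group. The inertia coinvariants of $T_p\mathcal J$ are an extension of $\mathcal Y\otimes\Z_p$ by $\Phi_\ell(1)$. On the two terms $w\Fr_\ell$ acts by scalars with ratio $N\ell\equiv-1$, so the extension splits compatibly with Hecke operators and $w$. We obtain a $w$-invariant functional $T_p\mathcal J\to O/p^l$. It has the Hecke eigenvalues of $g$ at all good places, including those above $p$.

By the Eichler--Shimura relation, the Galois action on the span of this functional satisfies the Cayley--Hamilton identity of $T_g/p^l$. So it factors through $M_2(O/p^l)$, as in \cite{BLR}. Thus the functional factors through a $w$-invariant Galois map $T_p\mathcal J\to(T_g/p^l)^2$.

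\emph{The classes.} The sum $\mathcal P(\xi_l)$ is a $J$-linear combination of sums $\sum_t\chi'\xi_l(t)\phi_0(tb)$, where $\mathcal U$ fixes the CM point attached to $b$. Fix one such $b$. Project the CM point to $\mathcal J$ using a Hecke operator with unit eigenvalue; this is possible as $\bar\rho$ is irreducible. Apply the Kummer map and the map just constructed, twist, and corestrict to $M'$. Depending on the normalisation of Shimura reciprocity, we may have to exchange $\mathcal P$ and $\mathcal P'$ here. We get two classes $\kappa_1,\kappa_2\in H^1(M',W_l^*(1))$. Their residues at $\ell$ lie in an eigenline of $\Fr_\ell$, and our sum is a linear function of these residues.

The local pairings of $\mathbf s$ with $\kappa_i$ add up to zero. They vanish outside $S\cup Q_l\cup\{\ell\}$. At $Q_l$ they have bounded order by (a). At $v\in S$ prime to $p$, the whole local cohomology has bounded exponent, by purity and because $\xi_l$ is trivial there.

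Let $v\mid p$. Since $v$ is not split over $F'$, the CM point is defined over a fixed finite extension of $M'_v$. The relevant part of $\mathcal J$ has good ordinary reduction, and its connected part maps to zero in $T_g^-/p^l$. So over that extension the image of $\kappa_i$ in the cohomology of $T_g^-/p^l$ is unramified, hence of bounded order. The pairing at $v$ therefore has bounded order too.

It follows that the pairing at $\ell$ has bounded order. By the choice of $\ell$, the residues of the $\kappa_i$ tend to zero. The bounds do not depend on $b$, which proves the proposition.
\end{proof}

\subsection{Auxiliary variables}\label{aux}
Choose $n'\ge n$ such that every finite order zero of $L$ is trivial on $\Gamma_{n'}$. Put $M^\dagger=M_{n'}$, and let $\mathcal W$ be as in lemma \ref{vatsal}. Let $L^\dagger(\omega,\psi)$ be the measure of corollary \ref{uniform} over $M^\dagger$, with $Q$ empty, at the character $\chi\omega\psi$. Then
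\begin{equation}\label{nonzero}
L^\dagger(\cdot,\psi)\ne0\qquad\text{for every character $\psi$ of $\Gamma_n$ of finite order.}
\end{equation}
If $\psi$ is trivial on $\Gamma_{n'}$ this is lemma \ref{vatsal}. Otherwise take $\omega=1$.

Let $\widetilde M$ be the maximal abelian pro-$p$ extension of $M_\infty$. The image of $G_{\widetilde M}$ in $\mathrm{Aut}(T_g)$ is irreducible and contains $-1$. It also contains a nontrivial unipotent element. Indeed, inertia at a prime dividing $N$ and one of its conjugates give two noncommuting unipotent elements in the image of $G_{M_\infty}$, and their logarithms generate a perfect Lie algebra. Choose $\tau_0\in G_{\widetilde M}$ acting as a nontrivial unipotent element.

For a zero $\psi_0$ of $A$ put $W=T_g[1/p]\otimes\chi\psi_0$. Let $\Sel$ be $H^1$ of the primitive complex of $W$, and $\Sel^*$ that of $W^*(1)$. These are subspaces of Galois cohomology, since $W^-$ has no invariants at $p$ even over $M_\infty$. They have the same dimension $r_0\ge1$. Fix $r$ larger than all the $r_0$.

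\begin{lemma}\label{position}
There are $\tau_1,\dots,\tau_r\in G_{\widetilde M}$, acting on $T_g$ as $\tau_0$ does, with the following property. For every zero $\psi_0$ and every set $I$ of $r_0$ indices, evaluation at the $\tau_i$ gives an isomorphism $\Sel\to\bigoplus_{i\in I}W/(\tau_0-1)W$, and likewise for $\Sel^*$.
\end{lemma}

\begin{proof}
Choose the $\tau_i$ successively. At each step we need finitely many given nonzero classes to be nonzero at $\tau_i$. Because of the element $-1$, each class restricts to a nonzero homomorphism on the kernel of $G_{\widetilde M}\to\mathrm{Aut}(T_g)$, and its image spans the representation. So each class excludes at most one coset of a subgroup of infinite index. Finitely many such cosets do not cover the group.
\end{proof}

Suppose the Frobenius at a prime $v$ of $M$ is close enough to $G_{\widetilde M}$. Then $Nv\equiv1\bmod p^l$ and every class in $H^1(G_{M,S},\mu_{p^l})$ is trivial at $v$. By Poitou--Tate duality there is a character $\varrho_v:G_M\to\Z/p^l$ which is totally ramified at $v$, trivial at $S$ and unramified elsewhere. All auxiliary primes below are of this kind and have degree one over $\Q$. Call $v$ \emph{silent} if $\bar\rho(\Fr_v)=-1$. At a silent prime and its conjugate, the local cohomology vanishes and the Euler factors are units.

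For integers $k\le l$ we construct a character
\[
\Theta=\chi\cdot\psi_X\cdot(1+s)^{\beta}\prod_{i=1}^r(1+t_i)^{\xi_i}(1+x_i)^{\kappa_i}
\]
of $G_M$, with values in the appropriate quotient of $\mathcal R=O[[X,s,t,x]]$. Here $\psi_X$ is the tautological character of $\Gamma_n$. Let $Q$ be the set of all auxiliary primes and their conjugates. Let $L'_{k,l}$ be the measure $L_Q$ over $M^\dagger$, evaluated at $\Theta$ times the tautological character of $\mathcal W$. The choices are made in the following order, using new primes at each step.
\begin{enumerate}
\item $\beta:G_M\to\Z/p^k$ is a nonempty sum of characters $\varrho_v+\varrho_v^c$ with $v$ silent. It does not depend on $l$, and it extends to $G_F$. By lemma \ref{ramsey} we choose it so that the measure is independent of $s$ modulo the $k$th power of the maximal ideal.
\item $\xi_i:G_M\to\Z/p^l$ is a nonempty sum of characters $\varrho_v-\varrho_v^c$ with $v$ silent. We choose these successively so that the measure is independent of $t_i$ modulo the $l$th power of the maximal ideal.
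\item $\kappa_i=\varrho_{v_i}-\varrho_{v_i}^c$, with values in $\Z/p^l$. The Frobenius at $v_i$ approximates $\tau_i\sigma_i$, with precision increasing with $l$. Here $\sigma_i$ is an inertia element at a prime used for $\xi_i$, chosen so that $\xi_i(\sigma_i)=1$.
\end{enumerate}

Let $A'_{k,l}$ be $A_{S\cup Q}$ over $M^\dagger$ for the same character as $L'_{k,l}$. Let $A_{k,l}$ and $L_{k,l}$ be the two series over $M$ for $\Theta$, divided by their Euler factors at $S\setminus\{\p\}$. These Euler factors depend only on $X$, and $L_{k,l}$ is integral by lemma \ref{fe} and Weierstrass division.

The Selmer complexes have bounded rank, as only $2r$ auxiliary primes are not silent. Let $l\to\infty$ and then $k\to\infty$ along subsequences. By compactness we may assume that the series converge, and also the matrices of the complexes and of their localisation maps. The limits are
\[
A_\infty,L_\infty\in\mathcal R,\qquad A'_\infty,L'_\infty\in\mathcal R[[\mathcal W]].
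\]

For $v\in\{v_i,v_i^c\}$ let $z_v$ be the limit of $\Theta(\Fr_v)$, and put $x_v=x_i$, $y_v=(z_v-1)^2$ and $u_i=z_{v_i}-1$. Modulo the $x_j$ we have $z_{v_i}=(1+s)(1+t_i)$ and $z_{v_i^c}=(1+s)/(1+t_i)$. So $(X,s,u,x)$ are also coordinates on $\mathcal R$. By construction,
\begin{equation}\label{euler}
L'_\infty|_{x=0}=\text{unit}\cdot\prod_vy_v^{[M^\dagger:M]}\cdot L^\dagger,\qquad L_\infty|_{x=0}=\prod_vy_v\cdot\widetilde L,
\end{equation}
where $\widetilde L|_{s=t=0}$ has the same divisor as $L$.

In the limit, the local complex at $v$ is the Koszul complex of the commuting operators $x_v$ and $z_v\Fr_v-1$ on $T_g\otimes\mathcal R$, with $\Fr_v$ unipotent and nontrivial. After inverting $p$, it is the Koszul complex of $(x_v,y_v)$ on $\mathcal R$. Global $H^2$ surjects onto the sum of these local $H^2$, since $\bar\rho$ is irreducible. Consequently $A_\infty$ and $A'_\infty$ vanish on
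\[
\mathcal Z=\{x_1=u_1=0\}.
\]

\subsection{Irreducibility}
Give $X,s,u_i,x_i$ the weights $0,1,2,4$. Write $\mathrm{in}(\cdot)$ for the part of lowest weight of a power series. This operation is multiplicative.

\begin{proposition}\label{irred}
Exactly one irreducible factor $\mathcal H$ of $A_\infty$ vanishes on $\mathcal Z$. Up to a unit, $\mathrm{in}(\mathcal H|_{x=0})=s^bA\prod_iu_i^2$ for some $b\ge0$.
\end{proposition}

\begin{proof}
Localise at a point $(\psi_0,s=u=x=0)$ of characteristic zero. By the surjectivity on $H^2$, we can choose bases so that the differential of the Selmer complex consists of a block $\mathbf d_0$ and $2r$ rows $x_v\mathbf b_v-y_v\mathbf a_v$. Here $\mathbf a_v$ and $\mathbf b_v$ give the values of a cocycle on inertia and on Frobenius at $v$.

Expand the determinant in these rows. For $v=v_i^c$ we have $\mathrm{in}(y_v)=4s^2$, which has smaller weight than $x_v$. Hence $\mathrm{in}(A_\infty)=s^{2r}\mathcal D$, where
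\[
\mathcal D=\sum_{I\subset\{1,\dots,r\}}\Delta_I(X)\prod_{i\in I}x_i\prod_{i\notin I}u_i^2 .
\]
Locally, and up to a unit, $\Delta_I$ is the determinant formed from $\mathbf d_0$, the rows $\mathbf b_{v_i}$ for $i\in I$, and the rows $\mathbf a_v$ at the other primes. In particular $\Delta_\emptyset=A$ up to a unit.

Let $\psi_0$ be a zero of $A$. Then $\Delta_I(\psi_0)=0$ exactly when there is a nonzero class with $\mathbf b_{v_i}=0$ for $i\in I$ and $\mathbf a_v=0$ at the other primes. If $|I|<r_0$, there is such a class in $\Sel$. Suppose $|I|=r_0$. By global reciprocity, the values $(\mathbf a_{v_i})_{i\in I}$ of such a class are orthogonal to the localisation of $\Sel^*$. They vanish by lemma \ref{position}. So the class lies in $\Sel$, and it is zero by the same lemma. Thus
\[
\Delta_I(\psi_0)=0\ \text{ for }|I|<r_0,\qquad \Delta_I(\psi_0)\ne0\ \text{ for }|I|=r_0 .
\]

It follows that $\mathcal D$ is irreducible in $O[[X]][1/p][u,x]$. Indeed, it is linear in each $x_i$, so a factorisation partitions the $x_i$ into two sets $I_1,I_2$. Suppose both are nonempty. At $\psi_0$, the part of lowest degree in $x$ is a product of two homogeneous polynomials. Then $|I\cap I_1|$ is the same for all $I$ of size $r_0$, which is impossible as $0<r_0<r$. So one factor is free of $x$, and it divides $A\prod u_i^2$. But the $\Delta_I$ have no common zero and no $u_i$ divides $\mathcal D$. So this factor is a unit.

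Therefore one irreducible factor $\mathcal H$ of $A_\infty$ has initial form $s^b\mathcal D$. The others have initial form a power of $s$, up to a unit, so they do not vanish on $\mathcal Z$.
\end{proof}

\subsection{Proof of proposition \ref{shift}}
Extend $\iota$ by inverting $1+s$ as well as $1+X$, and put $\mathcal N=L'_\infty\cdot L'^{\,\iota}_\infty$. Let $\mathcal H'$ be an irreducible factor of $A'_\infty$ vanishing on $\mathcal Z$.

\begin{proposition}\label{slices}
$\mathcal H'$ divides $\mathcal N$.
\end{proposition}

\begin{proof}
A \emph{slice} is a pair $(\psi,\omega)$, where $\omega$ is a finite order character of $\mathcal W$ and $\psi$ specialises $1+X$ and $1+s$ to roots of unity. The remaining variables are $(t,x)$. Write $\psi_{cyc}$ for the cyclotomic part of $\psi$ and $\varepsilon$ for the value of $1+s$. Call the slice \emph{good} if
\begin{itemize}
\item $A'_\infty$ is not identically zero on it;
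\item $\varepsilon$ has the same order as $\psi$;
\item $L^\dagger(\omega,\psi_{cyc}^j)\neq0$ for all $j$.
\end{itemize}
By (\ref{nonzero}), the good slices are Zariski dense in $\mathrm{Spec}\,O[[\mathcal W,X,s]]$. We claim that on a good slice
\begin{equation}\label{zeros}
A'_\infty(\psi,\omega;t,x)=0\quad\Longrightarrow\quad\prod_jL'_\infty(\psi^j,\omega;t,x)=0,
\end{equation}
where $j$ runs modulo the order of $\psi$.

First fix a large $k$, and let $A'_k,L'_k$ be the limits as $l\to\infty$. Then $\psi$ is a character of $G_F$. Let $F'$ be the extension of $F_{n'}$ which it cuts out, and put $\chi'=\chi\omega$. Neither depends on $l$. Take a zero $(t,x)$ of $A'_k(\psi,\omega;\cdot)$. Suppose that $(t,x)\ne0$ and that $(x_v,y_v)\ne0$ for all $v$.

Specialise $\prod(1+t_i)^{\xi_i}(1+x_i)^{\kappa_i}$ at this point. We get anticyclotomic characters modulo powers of $p$ tending to infinity, and they satisfy (a) and (b) of proposition \ref{es}. They satisfy (c) too. Indeed the Selmer complexes over $M^\dagger$ have bounded rank and determinants tending to zero, and restriction to $M'$ is injective on Galois cohomology. By proposition \ref{es}, the left side of (\ref{wald}) tends to zero. The right side is $\prod_jL'_{k,l}(\psi^j,\omega;\cdot)$ up to a constant independent of $l$, and (\ref{wald}) is an identity in the group ring. Hence $\prod_jL'_k(\psi^j,\omega;t,x)=0$.

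The excluded points form a set of codimension at least two. So the conclusion holds at all zeros of $A'_k(\psi,\omega;\cdot)$. Lemma \ref{hurwitz} now gives (\ref{zeros}) as $k\to\infty$.

On a good slice, $\mathcal H'$ vanishes at the point $u=x=0$. Take an irreducible factor of its restriction which passes through that point. By (\ref{zeros}) it divides some $L'_\infty(\psi^j,\omega;\cdot)$. At our point $1+t_i=\varepsilon^{-1}$. So by (\ref{euler}) the value of that function there is a nonzero number times a power of
\[
(\varepsilon^{j-1}-1)(\varepsilon^{j+1}-1).
\]
Therefore $\psi^j=\psi^{\pm1}$. Thus on every good slice, $\mathcal H'$ and $\mathcal N$ have a common factor through $u=x=0$. Lemma \ref{semi} finishes the proof.
\end{proof}

Restrict to $\omega=1$. By induction from $M^\dagger$ to $M$, the series $A'_\infty$ becomes $\prod_\zeta A_\infty^\zeta$ and $L'_\infty$ becomes $\prod_\zeta L_\infty^\zeta$, up to nonzero factors depending only on $X$. Here $\zeta$ runs over the characters of $\Gamma_n/\Gamma_{n'}$. The restriction of $\mathcal H'$ vanishes on $\mathcal Z$, so by proposition \ref{irred} it is divisible by some $\mathcal H^\zeta$.

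By proposition \ref{slices}, after changing $\zeta$, the irreducible series $\mathcal H^\zeta$ divides $L_\infty$ or $L_\infty^\iota$. Set $x=0$ and take initial forms, using (\ref{euler}). We find that $s^bA^\zeta\prod u_i^2$ divides $s^{2r}L\prod u_i^2$ or $s^{2r}L^\iota\prod u_i^2$. This proves proposition \ref{shift}, and with it theorem \ref{plus}. \qed

\section{The general case}\label{general}
\subsection{Proof of theorem \ref{abelian}}
Theorem \ref{cong} gives the integrality, and both series have $\mu=0$ by corollary \ref{degree}. We must show that their Weierstrass polynomials agree. If $(f/M_n,\chi)$ has root number $+1$, this is theorem \ref{plus}. Suppose that it has root number $-1$, and fix $k$.

The image of Galois on $T_pE$ contains an element with eigenvalues $1$ and a primitive $(p-1)$st root of unity. So there is a prime $q\nmid pmN$ which is a primitive root modulo $p$ and has $a_q\equiv1+q\bmod p^k$. Let $R^{St}$ be the deformation ring of $\bar\rho$ over $\Q$ with cyclotomic determinant and the following local conditions: flat at $p$, unramified outside $pNq$, and on the Steinberg component at the primes dividing $Nq$. We take the component of $E$ at the primes dividing $N$, and the split one at $q$. Then $T_pE/p^k$ gives a point $R^{St}\to\Z/p^k$.

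The ring $R^{St}$ is a quotient of one of Wiles's Hecke algebras \cite[Theorem 3.42]{DDT}. So it is finite over $\Z_p$, with reduced and modular generic fibre. The local lifting rings are Cohen--Macaulay \cite{Sho}, and the usual presentation over them \cite[\S4]{KW2} has expected dimension one. Hence $R^{St}$ is flat, and therefore reduced.

Its points in characteristic zero are allowable forms $g$ of level $Nq$. Their local root numbers agree with those of $f$ away from $q$. The places of $M_n$ above $q$ are inert over $F_n$ and odd in number, and each contributes $-1$. So theorem \ref{plus} applies to every such $g$.

Pull back $\mathbf L_n$ and the determinant of the Selmer complex, for the set $S\cup\{q\}$, along $R_{n,S\cup\{q\}}\to R^{St}$, and evaluate at $\chi$. Their Weierstrass polynomials agree at every $g$, hence over $R^{St}[\chi]$. So they agree for $f$ modulo $p^k$. Cancel the monic polynomial coming from the Euler factors at $q$, and let $k\to\infty$. \qed

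\subsection{Proof of theorem \ref{main}}
Let $S=\{q\mid pmN\}$, and form the Selmer complex over $\Q$ of $T_pE\otimes\Lambda(G)$. It is a two term complex of projective modules. By (C) and Nakayama's lemma it becomes acyclic over $\Lambda(G)_{\mathcal S}$, and the two modules are isomorphic. Its differential defines $\mathcal A\in K_1(\Lambda(G)_{\mathcal S})$. The norm of $\mathcal A$ to $G_n$ has image $A_n\in\Lambda(G_n^{ab})$, which is $A_S$ for the tautological character.

Put $w_n=L_n/A_n$. It is a unit in the localisation of $\Lambda(G_n^{ab})$ at the prime $(p)$ of $\Lambda(\Gamma_n)$. By theorem \ref{abelian} it is a unit of $\Lambda(G_n^{ab})[1/p]$. Hence $w_n\in\Lambda(G_n^{ab})^\times$.

Both $(L_n)$ and $(A_n)$ satisfy conditions M1--M3 of lemma \ref{k1}. For $(L_n)$, the first two follow from the interpolation formula and the third is theorem \ref{cong}. The quotient of $\Lambda(G_n^{ab})^{\Sigma_n}$ by the traces is a sum of modules $\Lambda(\Gamma_n)/p^i$, so $A_n$ is not a zero divisor on it. Thus $(w_n)$ satisfies M1--M3 as well. It therefore comes from some $w^0\in K_1(\Lambda(G_0))$.

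To pass to $G$, let $w^{ab}\in\Lambda(\Z_p^\times)^\times$ be the ratio of the two sides of (C). View it in $K_1(\Lambda(G))$ through a section of $G\to\Z_p^\times$. Divide $w^0$ by the norm of $w^{ab}$. The quotient has trivial image in $\Lambda(\Gamma_0)^\times$, so it lies in a pro-$p$ group and has a $(p-1)$st root $w'$ there. Let $w$ be the product of $w^{ab}$ and the image of $w'$ in $K_1(\Lambda(G))$.

On characters of $\Z_p^\times$, the element $w$ agrees with $w^{ab}$. Every other irreducible Artin representation of $G$ is $\Ind_{G_n}^G\vartheta$ for some $n$ and $\vartheta$. Its restriction to $G_0$ is a sum of $p-1$ conjugate representations, on which $w'$ takes the same value. So $w(\Ind\vartheta)=w_n(\vartheta)$. Therefore
\[
\mathcal L=w\,\mathcal A\prod_{q\mid N}(1-a_qq^{-1}\Fr_q)^{-1}
\]
satisfies (i).

For (ii), $\partial\mathcal A$ is the class of the dual of $H^1$ of the Selmer complex of $E[p^\infty]$ over $\mathcal K$. By Coates--Greenberg \cite{CG}, this $H^1$ is an extension of the Selmer group with no conditions at $q\mid mN$ by $\bigoplus_{v\mid p}\widetilde E(\mathbb F_p)[p^\infty]$. The last group is finite. Its class in $K_0(\mathfrak M_H(G))$ is zero, because each constituent is the cokernel of $p$ on a lattice.

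At $q\mid m$, $q\neq p$, the local $H^1$ over $\mathcal K$ vanishes. At $q\mid N$, the sum of the local $H^1$ is dual to $\Lambda(G)/\Lambda(G)(1-a_qq^{-1}\Fr_q)$. The localisation map onto these groups is surjective. Indeed, Selmer groups are cotorsion over every finite extension of $M_\infty$ in $\mathcal K$, so it is surjective there \cite[Proposition 2.1]{GV}. Hence $\partial\mathcal L=[\mathcal X]$. \qed

\section{Appendix: algebraic lemmas}\label{appendix}
\subsection{$K_1$ of $\Lambda(G_0)$}
For a square matrix $a$ over $\Lambda(G_0)$, let $\theta_n(a)\in\Lambda(G_n^{ab})$ be the determinant obtained by restricting scalars to $\Lambda(G_n)$ and abelianising. For a sequence $a_n\in\Lambda(G_n^{ab})$, consider the following conditions.
\begin{itemize}
\item[M1.] For $i\le j$, the norm of $a_i$ to $\Lambda(H_i\times\Gamma_j)$ is the image of $a_j$.
\item[M2.] $a_n$ is fixed by $\Sigma_n$.
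\item[M3.] $a_n\equiv\ver a_{n-1}$ modulo $\Tr_{\Sigma_n}\Lambda(G_n^{ab})$.
\end{itemize}

\begin{lemma}\label{k1}
(i) For any $a$, the sequence $(\theta_n(a))$ satisfies M1--M3. (ii) A sequence of units satisfying M1--M3 comes from $K_1(\Lambda(G_0))$.
\end{lemma}

\begin{proof}
Let $\bar G$ be a finite quotient of $G_0$ which is a semidirect product of two cyclic groups. Kakde \cite[Theorem 7.1]{Ka}, following Kato \cite{Kato05}, identifies $K_1(J[\bar G])$ with the tuples of units satisfying M1--M3, where $\ver$ acts on $J$ by Frobenius.

For (i), apply this to $a+z$, which is invertible for almost all roots of unity $z\in J$. The conditions are polynomial in $z$, since Frobenius sends $z$ to $z^p$. So they hold at $z=0$.

For (ii), the element of $K_1(J[\bar G])$ is fixed by Frobenius, so it comes from $K_1(\Z_p[\bar G])$ \cite{IV}. Pass to the limit by compactness.
\end{proof}

\subsection{Tate cohomology of complete intersections}
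We use the notation of section \ref{congsec}. Let $j\ge1$, and let $\Sigma'$ be a subgroup of $\Sigma_j$ containing $C_p$.

\begin{lemma}\label{tate}
The map $\ver$ induces $\hat H^0(C_p,R_j)=R_{j-1}/p$, and $\hat H^1(C_p,R_j)=0$. Each $P_j\to R_j$ has an equivariant $\Z_p$-linear section $\mathsf s_j$. Every element of $R_j^{\Sigma'}$ is congruent modulo $\Tr_{\Sigma'}R_j$ to $\ver\mathsf s_{j-1}(y')$ for some $y'\in R_{j-1}^{\Sigma'}$.
\end{lemma}

\begin{proof}
The monomial basis gives the first assertion for $P_j$. The $C_p$-norm $P_j\to\hat H^0(C_p,P_j)=P_{j-1}/p$ is a ring homomorphism, and it is the natural projection. We now impose the relations one $C_p$-orbit at a time.

Let $a_1,\dots,a_p$ be a cyclically permuted regular sequence in a ring $B$. The middle terms of its Koszul complex are induced modules. So there is a long exact sequence
\[
\to\hat H^{i+p-1}(B)\to\hat H^i(B)\to\hat H^i(B/(a))\to .
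\]
The first map is multiplication by a universal class of degree $p$ in the $a_i$. The case $B=\Z[a_1,\dots,a_p]$ shows that this class is a unit times $a_1\cdots a_p$. By lemma \ref{pres}, these norms form a regular sequence in $P_{j-1}/p$. The first assertion follows.

Now argue by induction on $j$; the section $\mathsf s_0$ exists by flatness. The map $\ver\circ\mathsf s_{j-1}:R_{j-1}\to R_j$ is an isomorphism on the Tate cohomology of $C_p$. Complete it to a surjection $R_{j-1}\oplus\mathcal Q\to R_j$, with $\mathcal Q$ a projective compact $\Z_p[\Sigma_j]$-module. The kernel is $\Z_p$-flat and cohomologically trivial for $C_p$. It is therefore projective over $\Z_p[\Sigma_j]$, since freeness over $\mathbb F_p[\Sigma_j]$ can be tested on $C_p$. As $R_j$ is $\Z_p$-flat, the surjection splits. It factors through $P_j$, which gives both remaining assertions.
\end{proof}

\begin{lemma}\label{division}
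Let $\eta_j\in\mathcal M_j$ be invariant elements with $\eta_j-\ver\eta_{j-1}\in\Tr_{\Sigma_j}\mathcal F_j$. Suppose that $\eta_0$ generates $\mathcal M_0$.
\begin{itemize}
\item[(i)] Each $\eta_j$ generates $\mathcal M_j$.
\item[(ii)] Let $y_j\in R_j^{\Sigma'}$ and $y_{j-1}\in R_{j-1}^{\Sigma'}$. If $y_j\eta_j-\ver(y_{j-1}\eta_{j-1})\in\Tr_{\Sigma'}\mathcal F_j$, then $\lambda(y_j)\equiv\lambda(y_{j-1})\bmod|\Sigma'|$.
\end{itemize}
\end{lemma}

\begin{proof}
The group $\Sigma'$ acts freely on the monomials not fixed by $C_p$, and on $U_j\setminus U_{j-1}$. So $\ver:\mathcal F_{j-1}\to\mathcal F_j$ is an isomorphism on $\hat H^0(\Sigma',\cdot)$. Also $\ver(t)\ver(\eta)=\ver(t\eta)$.

(i) By duality for complete intersections, $\mathcal M_j$ is canonically $R_j$ tensored with the determinants, or their duals, of three lattices: the generators, the relations, and $U_j$. A group of odd order acts trivially on these determinants. So $\mathcal M_j$ has an invariant generator $\eta^0$.

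Write $\eta_j=y\eta^0$. Let $y'\in R_{j-1}/p$ and $\eta'\in\mathcal F_{j-1}/p$ be the classes of $y$ and $\eta^0$ in $\hat H^0(C_p,\cdot)$. The norms of the relations kill $\eta^0$, so $\eta'$ factors through $R_{j-1}$, and $\eta_{j-1}=y'\eta'$.

For $u\in U_{j-1}$, let $u'\in R_{j-1}/p$ be the class of its image in $R_j$. Then $u'\eta'=[u]\eta'$, and so $u'\eta_{j-1}=[u]\eta_{j-1}$. By induction $\eta_{j-1}$ is a generator, so $u'$ is the image of $u$ in $R_{j-1}/p$. Hence $\eta'$ is $\Lambda(U_{j-1})$-linear, that is, it lies in $\mathcal M_{j-1}/p$. It follows that $y'$ is a unit, and so is $y$.

(ii) Use induction on $|\Sigma'|$. Choose $y'$ for $y_j$ as in lemma \ref{tate}. Then $\lambda(y_j)\equiv\lambda(y')\bmod|\Sigma'|$, and
\[
(y'-y_{j-1})\eta_{j-1}\in\Tr_{\Sigma'}\mathcal F_{j-1}=p\Tr_{\Sigma'/C_p}\mathcal F_{j-1}.
\]
As $\mathcal F_{j-1}/\mathcal M_{j-1}$ has no $p$-torsion, $y'-y_{j-1}=py''$, where $y''\eta_{j-1}$ is a trace for $\Sigma'/C_p$. The inductive hypothesis, applied to the pair $(y'',0)$, gives $\lambda(y'')\equiv0\bmod|\Sigma'|/p$.
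\end{proof}

\subsection{Power series}
\begin{lemma}\label{ramsey}
Let $B$ be a finite ring of $p$-power order and let $e\ge1$. There is $k$ with the following property. For any $\mathcal G\in B[[X_1,\dots,X_k]]$, there is a nonempty set $I$ such that substituting $X_i=t$ for $i\in I$, and $X_i=0$ otherwise, gives $\mathcal G(0)$ modulo $t^e$.
\end{lemma}

\begin{proof}
The result of the substitution is $\sum_{I'\subset I,\,|I'|<e}c_{I'}$, where $c_{I'}\in B[t]/t^e$ collects the monomials with support $I'$. By Ramsey's theorem we can find $I$ of any prescribed size $p^a$ on which $c_{I'}$ depends only on $|I'|$. For large $a$, the binomial coefficients $\binom{p^a}{i}$ with $0<i<e$ vanish in $B$.
\end{proof}

\begin{lemma}\label{hurwitz}
Let $\mathcal A_k\to\mathcal A\ne0$ and $\mathcal B_k\to\mathcal B$ in $O[[z_1,\dots,z_e]]$. If $\mathcal B_k$ vanishes at every zero of $\mathcal A_k$ in the open polydisc, then $\mathcal B$ vanishes at every zero of $\mathcal A$.
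\end{lemma}

\begin{proof}
Restrict to a line through the given zero on which $\mathcal A$ is nonzero. By Newton polygons, the zero is a limit of zeros of the $\mathcal A_k$.
\end{proof}

\begin{lemma}\label{semi}
Let $B$ be a power series ring over $O$, and let $\mathcal H',\mathcal N\in B[[z_1,\dots,z_e]]$ be coprime after inverting $p$. For all points of $\mathrm{Spec}\,B[1/p]$ outside a proper closed subset, their specialisations have no common factor vanishing at $z=0$.
\end{lemma}

\begin{proof}
The ring $\mathrm{Frac}(B)[[z]]$ is the completion of $B[[z]]$ at the prime $(z)$. So in it the two series generate the unit ideal or an ideal of height two. After adding $e-2$ linear forms with integer coefficients, the ideal contains $(z)^a$ for some $a$. By Nakayama's lemma this containment can be tested modulo $(z)^{a+1}$. It is then witnessed by finitely many identities over $\mathrm{Frac}(B)$, which specialise wherever their denominators do not vanish.
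\end{proof}

\end{document}
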